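\documentclass[11pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{mydef}{Definition}[section]
\newtheorem{rem}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bq}{\mathbf{q}}
\newcommand{\be}{\mathbf{e}_3}
\newcommand{\F}{\mathcal{F}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Global weak solutions to the fluid-plate interaction problem in 3D and the size of the contact set}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider a three-dimensional incompressible viscous fluid beneath a clamped nonlinear plate, from a class that contains the Kirchhoff, von K\'arm\'an and Berger models. For general data, weak solutions were known to exist only until the plate first touches the bottom. We construct a weak solution for all time, for arbitrary data of finite energy and without damping in the plate, and we prove that almost every point of the plate which starts above the bottom stays above it forever. The construction combines a time discretization in Eulerian variables with a compactness argument that needs no lower bound for the gap. For damped plates that are initially separated from the bottom we obtain more. With square-root damping there is a global solution which is free of contact at almost every time. With Kelvin--Voigt damping and an initial displacement in $H^3$, no weak solution ever reaches the bottom.
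\end{abstract}

{\footnotesize\noindent\textbf{Keywords and phrases:} fluid-structure interaction, incompressible viscous fluid, nonlinear plate, global weak solution, contact

\medskip\noindent\textbf{AMS Mathematical Subject classification (2020):} 35Q30, 35D30, 74F10, 74K20}

\section{Introduction}

Weak solutions for a viscous incompressible fluid bounded by a plate or a shell have been constructed for many models. Chambolle et al.\ \cite{CDEG} treated a 3D fluid and a viscoelastic plate, and Grandmont \cite{G} removed the viscoelasticity. Muha and \v{C}ani\'c \cite{MC} introduced a constructive approach by time discretization. Linear and nonlinear Koiter shells were studied in \cite{LR} and \cite{MS}, and Trifunovi\'c and Wang \cite{TW} covered a general class of nonlinear plates. All these theorems stop when the fluid domain degenerates. In particular, the solution of \cite[Theorem 2.1]{TW} lives either forever or up to the first contact of the plate with the bottom.

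In 2D this restriction has been removed. Grandmont and Hillairet \cite{GH} excluded contact for a damped beam. Casanova, Grandmont and Hillairet \cite{CGH} let the damping vanish and obtained global weak solutions with possible contact, and Liu \cite{Liu} recently excluded contact for strong solutions with an undamped beam. In 3D, Bukal, Kukavica, Li and Muha proved two results for a periodic linear plate. In \cite{BKLM1} they excluded contact under the a priori assumptions $\bu\in H^1_tL^2_x$ and $\eta\in L^\infty_tH^{10/3}_x\cap H^1_tH^1_x$ on the velocity and the displacement. In \cite{BKLM2} they obtained global solutions when the initial energy is below a multiple of the squared mean height, so that the energy inequality itself prevents contact. For compressible fluids, global solutions with contact were constructed in \cite{KMT} for a bulk solid and in \cite{T} for a plate. The latter work also bounds the logarithm of the gap in $L^\infty_tL^1_x$.

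In this paper we return to the problem of \cite{TW} and prove that it has a \textbf{global weak solution for all data of finite energy}. We also show that, if the plate starts above the bottom, the points of the plate that ever touch it form a null set. The route of \cite{CGH} is not available, since it starts from global strong solutions. We use instead a time discretization that makes sense for any position of the plate. We then add damping to the plate and prove the distance estimate of \cite{GH,BKLM1} in 3D with no smallness and no a priori regularity assumption. It excludes contact at almost every time for square-root damping, and \textbf{at all times} for the viscoelastic plate of \cite{CDEG}. For the undamped plate we do not decide whether contact on a null set can occur.

\section{Preliminaries and main results}

We begin with the model and the assumptions on the plate. Next we introduce function spaces which remain meaningful when the gap closes, and finally we define weak solutions and state the results.

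\subsection{Model description}

Let $\Gamma\subset\R^2$ be a bounded connected Lipschitz domain and $\eta(t,X)$, $X\in\Gamma$, the vertical displacement of the plate. We place the bottom at $z=0$, so that the gap is $h=1+\eta$ and the fluid occupies $\Omega_{h(t)}$, where
\[
\Omega_h=\{(X,z): X\in\Gamma,\ 0<z<h(X)\}.
\]
With $\mu>0$, $\sigma=-pI+2\mu\mathbf D(\bu)$ and $\mathbf D(\bu)$ the symmetric gradient, the system is
\begin{equation}\label{sys}
\begin{aligned}
\partial_t\bu+(\bu\cdot\nabla)\bu=\nabla\cdot\sigma,\qquad \nabla\cdot\bu&=0 &&\text{in }\Omega_{h(t)},\\
\partial_t^2\eta+\Delta^2\eta+\F(\eta)-\gamma_1\Delta\partial_t\eta+\gamma_2\Delta^2\partial_t\eta&=-\be\cdot\sigma|_{z=h}(-\nabla\eta,1)^T &&\text{on }\Gamma,\\
\bu(t,X,h(t,X))&=\partial_t\eta(t,X)\,\be &&\text{on }\Gamma .
\end{aligned}
\end{equation}
The velocity vanishes on the bottom and on the side wall, and $\eta=\partial_\nu\eta=0$ on $\partial\Gamma$. The constants $\gamma_1,\gamma_2\ge0$ measure the square-root and the Kelvin--Voigt damping. \emph{The problem of \cite{TW} is the case $\gamma_1=\gamma_2=0$.}

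The initial values of $\eta,\partial_t\eta,\bu$ satisfy
\begin{equation}\label{data}
\eta_0\in H^2_0(\Gamma),\quad h_0:=1+\eta_0\ge0,\quad v_0\in L^2(\Gamma),\quad \bu_0\in L^2(\Omega_{h_0})^3 .
\end{equation}
We extend $\bu_0$ by $v_0\be$ above the plate and by zero elsewhere. The usual compatibility conditions, which we include in \eqref{data}, say that this extension is divergence free in $\R^3$.

The following assumptions on $\F:H_0^2(\Gamma)\to H^{-2}(\Gamma)$ will be used.
\begin{enumerate}
\item[(F1)] $\F$ maps weakly convergent sequences to strongly convergent ones.
\item[(F2)] $\F$ is the Fr\'echet derivative of a functional $\Pi$, and $\kappa\|\Delta\eta\|_2^2+\Pi(\eta)+C^*\ge0$ on $H_0^2(\Gamma)$ for some $0<\kappa<1/2$ and $C^*\ge0$.
\item[(F3)] $\F$ maps bounded sets of $H^2_0(\Gamma)$ to bounded sets of $H^{-1}(\Gamma)$.
\end{enumerate}
Here $\|\cdot\|_p$ is the $L^p$ norm. By (F1), $\F$ is bounded on bounded sets, and $\Pi(\eta)=\Pi(0)+\int_0^1\langle\F(s\eta),\eta\rangle ds$ is weakly sequentially continuous.

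\begin{rem}
The hypotheses (A1) and (A3) of \cite{TW} imply (F1) and (F2), respectively. Their hypothesis (A2) is not needed for our main theorem. Assumption (F3) enters only in Theorem \ref{damped}. The concrete plate models are discussed in Appendix \ref{appA}.
\end{rem}

\subsection{Functional setting}

Functions in $H^2_0(\Gamma)$ are extended by zero. We call $h$ a \emph{profile} if $h-1\in H_0^2(\Gamma)$. A profile is continuous on $\R^2$, and we allow it to change sign. Let $\chi_h$ be the indicator function of $\Omega_h$. As in \cite{CDEG,G,CGH}, we work with velocities that are continued outside the fluid. Let $V(h)$ be the space of all $\bu=(\bu',u_3)\in L^2_{loc}(\R^3)^3$ such that
\begin{enumerate}
\item[(V1)] $\nabla\cdot\bu=0$ in $\R^3$, and $\bu=0$ a.e.\ outside $\Gamma\times(0,\infty)$;
\item[(V2)] $\bu'\in H^1(\R^3)^2$, and $\bu'=0$ a.e.\ outside $\Omega_h$;
\item[(V3)] $u_3\in H^1(\{(X,z)\in\R^3:z<h(X)\})$.
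\end{enumerate}
Since $\partial_zu_3=-\nabla_X\cdot\bu'$, the derivative $\partial_z\bu$ belongs to $L^2(\R^3)$ and vanishes a.e.\ outside $\Omega_h$. Hence on almost every vertical line $\bu$ is absolutely continuous, is zero for $z\le0$, and equals $v(X)\be$ for $z\ge h(X)$. We call $v$ the \emph{trace} of $\bu$. The trace of a field named $\bq$ is always denoted by $\psi$. Set
\[
Q=\int_\R\bu'\,dz\in H^1(\R^2)^2,\qquad \omega=\Big(\int_0^{h^+}|\nabla\bu|^2dz\Big)^{1/2}.
\]
Integration along vertical lines gives
\begin{equation}\label{col}
\begin{gathered}
v=-\nabla\cdot Q,\qquad |\bu(X,z)-\bu(X,\bar z)|\le|z-\bar z|^{1/2}\omega(X),\\
|\bu|\le (h^+)^{1/2}\omega,\qquad |Q|\le(h^+)^{3/2}\omega .
\end{gathered}
\end{equation}
In particular $V(h)$ is a Hilbert space with the norm $\|\bu\|_{V(h)}=\|\nabla\bu\|_{L^2(\Omega_h)}=\|\omega\|_2$. For any two fields which equal $v\be$ and $\psi\be$ for large $z$, we write
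\[
(\bu,\bq)_h=\int_{\Omega_h}\bu\cdot\bq+\int_\Gamma v\psi .
\]
An element of $V(h)$ is determined by its horizontal part: $\bu=\E\bu'$, where
\[
\E\varphi=\Big(\varphi,\ -\int_{-\infty}^z\nabla_X\cdot\varphi\Big).
\]
If $\varphi\in C_c^\infty(\Omega_h)^2$, then $\E\varphi$ is a smooth element of $V(h)$ with trace in $C_c^\infty(\Gamma\cap\{h>0\})$. We shall often use the identity
\begin{equation}\label{swap}
\int_{\Omega_h}\partial_if\,\partial_jk=\int_{\Omega_h}\partial_jf\,\partial_ik,\qquad f\in H_0^1(\Omega_h),\ k\in H^1(\Omega_h),
\end{equation}
which is clear for $f\in C_c^\infty(\Omega_h)$ and follows in general by density.

\begin{lem}\label{basic}
Let $h$ be a profile and $\bu,\bq\in V(h)$.
\begin{enumerate}
\item[(1)] $\bu'\in H^1_0(\Omega_h)^2$. If $(\bu,\E\varphi)_h=0$ for a set of $\varphi$ dense in $H^1_0(\Omega_h)^2$, then $\bu=0$.
\item[(2)] $2\int_{\Omega_h}\mathbf D(\bu):\mathbf D(\bq)=\int_{\Omega_h}\nabla\bu:\nabla\bq$.
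\item[(3)] If $\bq$ is smooth, or if $\bu,\bq\in H^1(\Gamma\times(0,L))$ for some $L>\max h$, then
\[
\int_{\Omega_h}(\bu\cdot\nabla)\bu\cdot\bq+(\bu\cdot\nabla)\bq\cdot\bu=\int_\Gamma v^2\psi .
\]
\end{enumerate}
\end{lem}

\begin{proof}
(1) The cylinder $\Gamma\times(0,\infty)$ is Lipschitz. By Hardy's inequality, cutting $\bu'$ off at distance $\delta$ from its boundary produces an error that tends to zero in $H^1$. The resulting function has compact support in $\{X\in\Gamma,\ \delta\le z\le h(X)\}$, and a small downward translation moves this support into $\Omega_h$. Thus $\bu'\in H_0^1(\Omega_h)^2$. The map $\varphi\mapsto(\bu,\E\varphi)_h$ is continuous on this space, so under the stated hypothesis $(\bu,\bu)_h=(\bu,\E\bu')_h=0$.

(2) We have $\int\partial_iu_j\partial_jq_i=\int\partial_ju_j\partial_iq_i$, by \eqref{swap} if $i\le2$ or $j\le2$, and trivially if $i=j=3$. The sum over $i,j$ is zero by (V1).

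(3) In both cases $f=\bu\cdot\bq\in L^2\cap W^{1,3/2}(\Omega_h)$. By (1), $\int\bu'\cdot\nabla_Xf=-\int f\,\nabla_X\cdot\bu'=\int f\partial_zu_3$. Therefore $\int_{\Omega_h}\bu\cdot\nabla f=\int_{\Omega_h}\partial_z(u_3f)=\int_\Gamma v^2\psi$.
\end{proof}

\subsection{The weak formulation and main results}

Let $a(v,\psi)=\int_\Gamma(\gamma_1\nabla v\cdot\nabla\psi+\gamma_2\Delta v\Delta\psi)$. Finiteness of $a(v,v)$ is understood to include $v\in H_0^i(\Gamma)$ whenever $\gamma_i>0$. Define
\begin{align*}
E(t)&=\tfrac12(\bu(t),\bu(t))_{h(t)}+\tfrac12\|\Delta\eta(t)\|_2^2+\Pi(\eta(t)),\\
\B(\bq)&=\int_{\Omega_h}\big(\mu\nabla\bu:\nabla\bq-(\bu\cdot\nabla)\bq\cdot\bu\big)+\int_\Gamma\Delta\eta\Delta\psi+\langle\F(\eta),\psi\rangle+a(v,\psi),
\end{align*}
and let $E_0$ be the energy of the initial data. Testing the fluid equation with $\bq$ and the plate equation with $\psi$, and using the transport theorem and Lemma \ref{basic}(2), one is led to the following definition.

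\begin{mydef}[Weak solution]\label{def}
A pair $(\bu,\eta)$ is a weak solution on $[0,T_*)$ if:
\begin{enumerate}
\item[(1)] $\eta\in L^\infty(0,T_*;H_0^2(\Gamma))\cap W^{1,\infty}(0,T_*;L^2(\Gamma))$, $\eta(0)=\eta_0$ and $h=1+\eta\ge0$;
\item[(2)] $\bu$ is measurable, and for a.e.\ $t$ we have $\bu(t)\in V(h(t))$ with trace $v=\partial_t\eta$, and
\begin{equation}\label{en}
E(t)+\int_0^t\big(\mu\|\bu\|_{V(h)}^2+a(v,v)\big)\le E_0 ;
\end{equation}
\item[(3)] for every $\bq=\E\varphi$ with $\varphi$ smooth and compactly supported in the relatively open set $\{(t,x):0\le t<T_*,\ x\in\Omega_{h(t)}\}$,
\begin{equation}\label{weak}
\int_0^{T_*}\big(\B(\bq)-(\bu,\partial_t\bq)_h\big)\,dt=(\bu_0,\bq(0))_{h_0}.
\end{equation}
\end{enumerate}
The solution is \emph{global} if $T_*=\infty$.
\end{mydef}

Unless stated otherwise, $C$ depends only on $\Gamma,\mu,\gamma_1,\gamma_2,\F$ and the initial data.

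\begin{thm}[Main Theorem]\label{main}
Let $\gamma_1,\gamma_2\ge0$ and assume (F1), (F2). For all initial data \eqref{data}, the problem \eqref{sys} has a global weak solution. Every global weak solution satisfies
\begin{equation}\label{harnack}
\int_\Gamma\log\frac{\max_{0\le t\le T}h(t,X)}{\min_{0\le t\le T}h(t,X)}\,dX\le C(1+T)\qquad\text{for all }T>0,
\end{equation}
with the convention $0/0=1$. Consequently, for almost every $X\in\Gamma$, either $h(t,X)>0$ for all $t\ge0$, or $h(t,X)=0$ for all $t\ge0$.
\end{thm}

\begin{thm}[Damped plates]\label{damped}
Assume (F1)--(F3), \eqref{data} and $\min h_0>0$. Write $m(t)=\min_{\overline\Gamma}h(t,\cdot)$.
\begin{enumerate}
\item[(1)] If $\gamma_1>0$ and $\gamma_2=0$, there is a global weak solution such that, for all $t\ge0$,
\begin{equation}\label{ae}
\int_\Gamma\frac{dX}{h(t,X)}\le C(1+t),\qquad\int_0^t\log\frac1{m(s)}\,ds\le C(1+t)^3 .
\end{equation}
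In particular the contact times form a closed set of measure zero. At every time, the set $\{h(t,\cdot)=0\}$ has zero $2/3$-dimensional Hausdorff measure.
\item[(2)] If $\gamma_2>0$ and $\eta_0\in H^3_{loc}(\Gamma)$, then every weak solution on $[0,T_*)$ satisfies
\[
m(t)\ge\exp\big(-C(1+t)^3\big)\qquad\text{for all }0\le t<T_* .
\]
In particular the solution of Theorem \ref{main} never touches the bottom.
\end{enumerate}
\end{thm}

\begin{rem}
(1) On time intervals without contact, \eqref{weak} extends to test functions that need not be vertical near the plate or vanish near the rigid boundary (Lemma \ref{dense}). This is the usual weak formulation, which in \cite{TW} is written on a reference domain. So Theorem \ref{main} recovers the existence result of \cite{TW} up to the first contact and continues the solution for all later times.

(2) Definition \ref{def} is the 3D analogue of the notion of solution in \cite{CGH}. The test functions vanish near the contact set, so nothing is asserted about a reaction force carried by that set. If $h_0>0$, then by \eqref{harnack} all contact up to time $T$ takes place over one compact null subset of $\Gamma$. The maximum and minimum in \eqref{harnack} stand inside the integral. A bound for $\log h$ in $L^\infty_tL^1_x$, as in \cite{T}, would give a null set for each time separately.
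\end{rem}

We record the bounds that follow from \eqref{en} and (F2). There is $L$, depending only on the data, such that $h\le L-1$, and with $\Omega^L=\Gamma\times(0,L)$,
\begin{equation}\label{bounds}
\operatorname*{ess\,sup}_t\big(\|\eta\|_{H^2}+\|v\|_2+\|\bu\|_{L^2(\Omega^L)}\big)+\int_0^{T_*}\big(\|\bu\|_{V(h)}^2+a(v,v)\big)\le C .
\end{equation}
By the Sobolev embedding and the inequality $\|f\|_\infty^2\le C\|f\|_2\|f\|_{H^2}$,
\begin{equation}\label{holder}
|h(t,X)-h(\bar t,\bar X)|\le C\big(|t-\bar t|^{1/2}+|X-\bar X|^{1/2}\big).
\end{equation}

The approximate solutions are built in section 3, and their convergence is studied in section 4. Theorem \ref{main} is proved in sections 5.1 and 5.2, and Theorem \ref{damped} in sections 5.3--5.5. Two lemmas on nonnegative functions are deferred to Appendix \ref{appB}.

\section{Construction of approximate solutions}

In this section we discretize the problem in time, freezing the fluid domain during each step. We solve the resulting stationary problems, derive the energy inequality, and rewrite the scheme as a balance of momentum.

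\subsection{Formulation of the discrete problem}

Fix $0<\tau<1$ and put $\eta^0=\eta_0$, $\bu^0=\bu_0$, $v^0=v_0$ and $h^{-1}=h_0$. We write $h^n=1+\eta^n$ and $\chi^n=\chi_{h^n}$. Let $W^n=\{\bq\in V(h^n):\psi\in H_0^2(\Gamma)\}$, a Hilbert space with squared norm $\|\bq\|_{V(h^n)}^2+\|\Delta\psi\|_2^2$. We look for $\bu^{n+1}\in W^n$, with trace $v^{n+1}$ and with $\eta^{n+1}:=\eta^n+\tau v^{n+1}$, such that for all $\bq\in W^n$
\begin{multline}\label{scheme}
\frac1\tau\int_{\R^3}\Big(\frac{\chi^n+\chi^{n-1}}2\bu^{n+1}-\chi^{n-1}\bu^n\Big)\cdot\bq+\frac1\tau\int_\Gamma(v^{n+1}-v^n)\psi+c^n(\bu^{n+1},\bq)\\
+\mu\int_{\Omega_{h^n}}\nabla\bu^{n+1}:\nabla\bq+a(v^{n+1},\psi)+\int_\Gamma\Delta\eta^{n+1}\Delta\psi+\langle F^n(v^{n+1}),\psi\rangle=0 .
\end{multline}
Here $F^n(v)=\int_0^1\F(\eta^n+s\tau v)\,ds$ and
\[
c^n(\bu,\bq)=\frac12\int_{\Omega_{h^n}}(\bar\bu^n\cdot\nabla)\bu\cdot\bq-(\bar\bu^n\cdot\nabla)\bq\cdot\bu,\qquad\bar\bu^n=\frac{\bu^n}{1+\tau|\bu^n|}.
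\]
Note that $c^n(\bu,\bu)=0$ and
\begin{equation}\label{dg}
\tau\langle F^n(v),v\rangle=\Pi(\eta^n+\tau v)-\Pi(\eta^n).
\end{equation}

\begin{rem}
The skew-symmetric convection and the averaged weight in the first term are adapted from \cite{MC,TW}, where the weight is the Jacobian of a map onto a reference domain. Here no such map is used, and the scheme is defined even if $h^n$ vanishes or is negative somewhere.
\end{rem}

\subsection{Solvability and discrete energy estimates}

\begin{lem}\label{solve}
For every $n\ge0$ the problem \eqref{scheme} has a solution. The energies $E^n=\frac12(\bu^n,\bu^n)_{h^{n-1}}+\frac12\|\Delta\eta^n\|_2^2+\Pi(\eta^n)$ satisfy $E^0=E_0$ and
\begin{equation}\label{den}
E^{n+1}+\tau\big(\mu\|\bu^{n+1}\|_{V(h^n)}^2+a(v^{n+1},v^{n+1})\big)\le E^n .
\end{equation}
\end{lem}

\begin{proof}
For the unknown $\bu=\bu^{n+1}$, the problem has the form $\mathcal A(\bu,\bq)=\ell(\bq)-\langle F^n(v),\psi\rangle$. The linear form $\ell$ and the bilinear form $\mathcal A$ are bounded on $W^n$, by \eqref{col} and $|\bar\bu^n|\le1/\tau$. Moreover $\mathcal A(\bu,\bu)\ge\mu\|\bu\|_{V(h^n)}^2+\tau\|\Delta v\|_2^2$. By the Lax--Milgram lemma the problem is a fixed point equation $\bu=\mathcal T\bu$ in $W^n$, and $\mathcal T$ is continuous and compact by (F1). If $\bu=\lambda\mathcal T\bu$ with $0\le\lambda\le1$, then \eqref{dg} and (F2) give
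\[
\mu\|\bu\|_{V(h^n)}^2+\tau\|\Delta v\|_2^2\le|\ell(\bu)|+2\kappa\tau\|\Delta v\|_2^2+C(\tau,\eta^n).
\]
As $2\kappa<1$, such $\bu$ form a bounded set, and Schaefer's theorem provides a solution.

Now take $\bq=\tau\bu^{n+1}$ in \eqref{scheme}. The first integrand becomes
\[
\tfrac12\chi^n|\bu^{n+1}|^2-\tfrac12\chi^{n-1}|\bu^n|^2+\tfrac12\chi^{n-1}|\bu^{n+1}-\bu^n|^2 .
\]
For the plate terms we use \eqref{dg} and $x(x-y)\ge\frac12(x^2-y^2)$. This gives \eqref{den}.
\end{proof}

For $n\tau\le t<(n+1)\tau$ put
\[
\bu_\tau=\bu^{n+1},\quad v_\tau=v^{n+1},\quad h_\tau=h^n,\quad\eta_\tau=\eta^n+(t-n\tau)v^{n+1}.
\]
Then $\bu_\tau(t)\in V(h_\tau(t))$ and $\partial_t\eta_\tau=v_\tau$. By \eqref{den}, these functions satisfy \eqref{bounds} on $(0,\infty)$ uniformly in $\tau$, and $1+\eta_\tau$ satisfies \eqref{holder}. It follows that
\begin{equation}\label{over}
\|h^{n+1}-h^n\|_\infty\le C\tau^{1/2},\qquad h^n\ge-C\tau^{1/2}.
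\end{equation}
The second inequality follows from the first by induction, because \eqref{col} gives $v^{n+1}=0$ a.e.\ on $\{h^n\le0\}$. Thus the constraint $h\ge0$ will hold in the limit without having been imposed.

\subsection{The discrete balance of momentum}

Set
\[
\rho^n(\bq)=\frac1{2\tau}\int_{\R^3}(\chi^n-\chi^{n-1})\bu^{n+1}\cdot\bq=\frac1{2\tau}\int_\Gamma\int_{h^{n-1}}^{h^n}\bu^{n+1}\cdot\bq\,dz\,dX,
\]
and let $\B^n(\bq)$ be the sum of the last five terms on the left of \eqref{scheme}, minus $\rho^n(\bq)$. Then \eqref{scheme} reads
\begin{equation}\label{mom}
(\bu^{n+1},\bq)_{h^n}-(\bu^n,\bq)_{h^{n-1}}+\tau\B^n(\bq)=0 .
\end{equation}

\begin{lem}\label{rem}
Let $\bq=\E\varphi$ with $\varphi\in C_c^\infty(\Omega_{h^n}\cap\Omega_{h^{n-1}})^2$. Then $\rho^0(\bq)=0$, and for $n\ge1$
\[
\Big|\rho^n(\bq)-\frac12\int_\Gamma v^nv^{n+1}\psi\Big|\le C\tau^{1/4}\|\psi\|_\infty\|\bu^{n+1}\|_{V(h^n)} .
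\]
Moreover $|\B^n(\bq)|\le C\|\varphi\|_{C^5}(1+\|\bu^{n+1}\|_{V(h^n)})$ for $n\geq0$.
\end{lem}

\begin{proof}
For $z$ between $h^{n-1}(X)$ and $h^n(X)$ we have $\bq=\psi\be$, and $|u_3^{n+1}-v^{n+1}|\le C\tau^{1/4}\omega^{n+1}$ by \eqref{col} and \eqref{over}. Since $h^n-h^{n-1}=\tau v^n$ and $\|v^n\|_2\le C$, the first estimate follows. The second then follows from \eqref{bounds}, after all derivatives in $a(v^{n+1},\psi)$ are moved onto $\psi$.
\end{proof}

\section{Convergence of the approximate solutions}

We prove weak and then strong convergence. The results will be applied twice, so we state them for any sequence $(\bu_k,h_k)$ of measurable functions with the following properties.
\begin{enumerate}
\item[(C1)] $h_k(t)$ and $h(t)$ are profiles bounded above by $L-1$, $h$ is continuous, and $h_k\to h$ uniformly on $[0,T]\times\R^2$ for every $T$.
\item[(C2)] $\bu_k(t)\in V(h_k(t))$ and $\|\bu_k(t)\|_{L^2(\Omega^L)}\le C$ for a.e.\ $t$, and $\int_0^\infty\|\bu_k\|_{V(h_k)}^2\le C$.
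\item[(C3)] If $I$ is a compact interval and $\varphi\in C_c^\infty(\R^3)^2$ is supported in $\Omega_{h(t)}$ for all $t\in I$, then the functions $t\mapsto(\bu_k(t),\E\varphi)_{h_k(t)}$ are bounded in $BV(I)$ for large $k$.
\end{enumerate}

\subsection{Weak convergence}

By the Arzel\`a--Ascoli theorem, $\eta_\tau\to\eta$ locally uniformly along a sequence $\tau\to0$. The limit satisfies Definition \ref{def}(1) by \eqref{bounds} and \eqref{over}, and $\eta_\tau(t)\rightharpoonup\eta(t)$ in $H_0^2(\Gamma)$ for every $t$. The pairs $(\bu_\tau,h_\tau)$ satisfy (C1) and (C2) with $h=1+\eta$. They also satisfy (C3). Indeed, for small $\tau$ the support of $\varphi$ lies in $\Omega_{h^n}\cap\Omega_{h^{n-1}}$ whenever $n\tau\in I$, so \eqref{mom} and Lemma \ref{rem} bound the sum of the jumps.

\begin{lem}\label{wc}
Assume (C1) and (C2). Along a subsequence, $\bu_k\rightharpoonup\bu$ and $\chi_{h_k}\nabla\bu_k\rightharpoonup\chi_h\nabla\bu$ in $L^2((0,T)\times\Omega^L)$ for every $T$, where $\bu(t)\in V(h(t))$ for a.e.\ $t$. The analogous statement holds for bounded sequences that do not depend on time.
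\end{lem}

\begin{proof}
The fields $\bu_k$ are independent of $z$ for $z>L-1$. So we may assume that $\bu_k\rightharpoonup\bu$ in $L^2_{loc}([0,\infty)\times\R^3)$, $\bu_k'\rightharpoonup\bu'$ in $L^2(0,T;H^1(\R^3))$, and $\chi_{h_k}\nabla\bu_k\rightharpoonup G$ in $L^2$. Property (V1) is preserved. A compact subset of $\{z>h(t,X)\}$ lies above the graph of $h_k$ for large $k$, so $\bu'=0$ and $G=0$ there. A compact subset of $\{z<h(t,X)\}$ lies below that graph for large $k$, so $\nabla\bu=G$ there. As the graph of $h$ is a null set, (V2) and (V3) follow.
\end{proof}

\subsection{Strong convergence}

We argue at each fixed time, in the spirit of the version of the Aubin--Lions lemma in \cite{RS}. This avoids any quantitative comparison between the spaces $V(h_k(t))$.

\begin{lem}\label{sc}
Assume (C1)--(C3). Along a further subsequence, $\bu_k\to\bu$ in $L^2((0,T)\times\Omega^L)$ for every $T$. In particular the traces converge in $L^2((0,T)\times\Gamma)$.
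\end{lem}

\begin{proof}
\emph{Step 1.} Fix $t$ and a subsequence along which $\|\bu_k(t)\|_{V(h_k(t))}\le M$. We claim that it is precompact in $L^2(\Omega^L)$. Given $\delta>0$, choose a smooth $\tilde h$ on $\R^2$ with $h(t)-2\delta<\tilde h<h(t)-\delta$. For large $k$ we have $\tilde h<h_k(t)<\tilde h+3\delta$. The restrictions of $\bu_k(t)$ to $\{z<\tilde h\}$ are then bounded in $H^1$ and supported in a fixed bounded set. By Rellich's theorem and the compactness of the trace on the graph of $\tilde h$, the functions $\bu_k(t,X,\min\{z,\tilde h(X)\})$ are precompact in $L^2(\Omega^L)$. By \eqref{col} they differ from $\bu_k(t)$ by at most $(3\delta L)^{1/2}M$ in this space. Since $\delta$ is arbitrary, the claim follows.

\emph{Step 2.} Choose a countable family $\varphi_j\in C_c^\infty(\R^3)^2$ such that, for every open set $O$, the members supported in $O$ are dense in $H_0^1(O)^2$. (It suffices to arrange this for finite unions of balls with rational centres and radii.) The set $I_j=\{t\ge0:\operatorname{supp}\varphi_j\subset\Omega_{h(t)}\}$ is relatively open. Since $\chi_{h_k}\to\chi_h$ a.e., Lemma \ref{wc} shows that
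\begin{equation}\label{pt}
(\bu_k(t),\E\varphi_j)_{h_k(t)}\to(\bu(t),\E\varphi_j)_{h(t)}
\end{equation}
weakly in $L^2(0,T)$. By (C3) the convergence also holds in $L^1_{loc}(I_j)$. After a diagonal extraction, for a.e.\ $t$ we have \eqref{pt} for all $j$ with $t\in I_j$.

Fix such a $t$, at which also $\bu(t)\in V(h(t))$ and $\bu_k(t)\in V(h_k(t))$ for all $k$. Let $\tilde\bu$ be a limit point of a subsequence as in Step 1. By Lemma \ref{wc}, $\tilde\bu\in V(h(t))$. By \eqref{pt}, $(\tilde\bu-\bu(t),\E\varphi_j)_{h(t)}=0$ for every $\varphi_j$ supported in $\Omega_{h(t)}$. Lemma \ref{basic}(1) gives $\tilde\bu=\bu(t)$.

\emph{Step 3.} Let $e_k(t)=\|\bu_k(t)-\bu(t)\|_{L^2(\Omega^L)}^2\le C$ and $N_k=\{t:\|\bu_k(t)\|_{V(h_k(t))}>M\}$. Steps 1 and 2 show that $e_k(1-\mathbf 1_{N_k})\to0$ a.e., and $|N_k|\le C/M^2$ by (C2). Dominated convergence gives $\limsup_k\int_0^Te_k\le C/M^2$, and we let $M\to\infty$.
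\end{proof}

\section{Proof of the main results}

We first pass to the limit in the scheme and prove \eqref{harnack}. We then enlarge the class of test functions, derive the distance estimate for damped plates, and deduce Theorem \ref{damped}. Throughout, $J_r$ is the convolution in $X$ with a smooth, nonnegative, radial, compactly supported kernel of mass one at scale $r$, and $J_0$ is the identity. We set $b=|\nabla h|/\sqrt h$ on $\{h>0\}$ and $b=0$ elsewhere. For a weak solution, \eqref{bounds} and Lemma \ref{LV} give
\begin{equation}\label{b4}
\|b(t)\|_4\le C\qquad\text{for all }t .
\end{equation}

\subsection{Passage to the limit}

Let $\bu$ be the limit of $\bu_\tau$ from Lemmas \ref{wc} and \ref{sc}. Its trace is $v=\partial_t\eta$. Take $\bq=\E\varphi$ as in Definition \ref{def}(3), with $T_*=\infty$. For small $\tau$, Lemma \ref{rem} applies to $\bq^n=\bq(n\tau)$ for every $n$. We insert $\bq^n$ in \eqref{mom} and sum by parts to get
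\[
\tau\sum_{n\ge0}\B^n(\bq^n)-\int_0^\infty(\bu_\tau,\partial_t\bq)_{h_\tau}dt=(\bu_0,\bq(0))_{h_0}.
\]
The linear terms converge by Lemma \ref{wc}. The term with $\F$ converges by (F1) and dominated convergence, since $F^n(v^{n+1})$ is the mean of $\F(\eta_\tau)$ over the $n$-th step. By Lemma \ref{sc} and the continuity of translations in $L^2$, the step functions with values $\bu^n$ and $v^n$ converge strongly to $\bu$ and $v$. The same is true for $\bar\bu^n$, because $y\mapsto y/(1+\tau|y|)$ is $1$-Lipschitz. Together with Lemma \ref{rem}, this shows that $\tau\sum_n(c^n(\bu^{n+1},\bq^n)-\rho^n(\bq^n))$ tends to
\[
\frac12\int_0^\infty\Big[\int_{\Omega_h}\big((\bu\cdot\nabla)\bu\cdot\bq-(\bu\cdot\nabla)\bq\cdot\bu\big)-\int_\Gamma v^2\psi\Big]=-\int_0^\infty\int_{\Omega_h}(\bu\cdot\nabla)\bq\cdot\bu,
\]
where we used Lemma \ref{basic}(3). Thus \eqref{weak} holds. Along a subsequence $\bu_\tau(t)\to\bu(t)$ in $L^2(\Omega^L)$ for a.e.\ $t$. For these $t$, \eqref{en} follows from \eqref{den}, weak lower semicontinuity and the weak continuity of $\Pi$. Hence $(\bu,\eta)$ is a global weak solution.

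\subsection{The points that reach the bottom}

Let $(\bu,\eta)$ be any global weak solution. It suffices to prove \eqref{harnack} for $T\ge1$. For $\delta>0$ define
\begin{gather*}
S_\delta=\Big\{X\in\Gamma:\ \min_{[0,T]}h(\cdot,X)\le\delta,\ \max_{[0,T]}h(\cdot,X)\ge2\delta\Big\},\\
Z_\delta=\{(t,X)\in(0,T)\times\Gamma:\delta<h<2\delta\},\qquad K_\delta=\int_{Z_\delta}\big(1+\omega^2+|\Delta h|^2+b^4\big).
\end{gather*}

\begin{lem}\label{cross}
$|S_\delta|\le CK_\delta$, with an absolute constant $C$.
\end{lem}

\begin{proof}
Let $\theta:\R\to[0,1]$ be smooth, with $\theta=1$ on $(-\infty,1]$ and $\theta=0$ on $[2,\infty)$. Put $f=\theta(h/\delta)$. Since $\partial_th=-\nabla\cdot Q$,
\[
\partial_tf=f^{(0)}+\sqrt\delta\,\nabla\cdot f^{(1)},\qquad\delta\Delta f=f^{(2)},
\]
where, with $\theta',\theta''$ evaluated at $h/\delta$,
\[
f^{(0)}=\delta^{-2}\theta''\,Q\cdot\nabla h,\qquad f^{(1)}=-\delta^{-3/2}\theta'\,Q,\qquad f^{(2)}=\theta'\Delta h+\delta^{-1}\theta''|\nabla h|^2 .
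\]
These functions vanish a.e.\ outside $Z_\delta$. On $Z_\delta$, \eqref{col} bounds them by $C\omega b$, $C\omega$ and $C(|\Delta h|+b^2)$, respectively. In the rest of the proof norms are taken over $(0,T)\times\R^2$ unless indicated. By Young's inequality,
\[
\|f^{(0)}\|_1+\|f^{(1)}\|_1+\|f^{(0)}\|_{4/3}^{4/3}+\|f^{(1)}\|_2^2+\|f^{(2)}\|_2^2\le CK_\delta .
\]
Let $r_j=2^{-j}\sqrt\delta$. As $f$ is continuous, we have at every point
\[
f=J_{r_0}f+\sum_{j\ge0}f_j,\qquad f_j=(J_{r_{j+1}}-J_{r_j})f .
\]
The first term satisfies
\begin{equation}\label{low}
\|\partial_tJ_{r_0}f\|_1\le\|f^{(0)}\|_1+C\|f^{(1)}\|_1\le CK_\delta .
\end{equation}
The kernel is radial, so the symbol of $J_{r/2}-J_r$ is bounded by $Cr^2|\xi|^2$. Also $f$ is constant outside $\Gamma$. Hence $\|f_j\|_2\le Cr_j^2\|\Delta f\|_2\le C4^{-j}K_\delta^{1/2}$. Since $|f_j|\le1$, we also have $\|f_j\|_4\le C2^{-j}K_\delta^{1/4}$. Therefore
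\[
\|f_j\partial_tf_j\|_1\le C\|f_j\|_4\|f^{(0)}\|_{4/3}+C2^j\|f_j\|_2\|f^{(1)}\|_2\le C2^{-j}K_\delta .
\]
For $T\ge1$ one has $\max_t|f_j|^2\le\int_0^T(f_j^2+2|f_j\partial_tf_j|)\,dt$. Integrating in $X$, taking square roots and summing over $j$, we find
\begin{equation}\label{high}
\Big\|\sum_{j\ge0}\max_{[0,T]}|f_j|\Big\|_{L^2(\R^2)}\le CK_\delta^{1/2}.
\end{equation}
If $X\in S_\delta$, then $f(\cdot,X)$ takes both values $0$ and $1$. So at such a point either $\int_0^T|\partial_tJ_{r_0}f|\,dt\ge1/2$ or $\sum_j\max_t|f_j|\ge1/4$. The lemma follows from \eqref{low}, \eqref{high} and Chebyshev's inequality.
\end{proof}

A point $X$ belongs to $S_{2^k}$ for at least $\log_2(\max_th/\min_th)-2$ integers $k$, and for infinitely many if $\min_th=0<\max_th$. The sets $Z_{2^k}$ are disjoint. Hence, by \eqref{bounds} and \eqref{b4},
\[
\int_\Gamma\log_2\frac{\max_th}{\min_th}\le2|\Gamma|+\sum_{k\in\mathbb Z}|S_{2^k}|\le2|\Gamma|+C\int_0^T\!\!\int_\Gamma\big(1+\omega^2+|\Delta h|^2+b^4\big)\le CT .
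\]
This is \eqref{harnack}. For a.e.\ $X$ its integrand is finite for all $T\in\mathbb N$, which gives the last assertion. Theorem \ref{main} is proved.\qed

\subsection{Test functions in the absence of contact}

The next lemma uses the vertical contraction of \cite{CDEG} and two facts about a bounded connected Lipschitz domain $O$ (see \cite[sections III.3, III.4]{Galdi}). First, the divergence has a bounded linear right inverse from the mean-zero functions in $L^2(O)$ to $H^1_0(O)$ which preserves smoothness with compact support. Second, solenoidal $C_c^\infty(O)$ fields are dense among solenoidal $H_0^1(O)$ fields.

\begin{lem}\label{dense}
Let $(\bu,\eta)$ be a weak solution with $h>0$ on $[t_1,t_2]\times\overline\Gamma$. Then \eqref{weak} holds for every $\bq$ with $\bq(t)\in V(h(t))$ a.e.\ and
\begin{equation}\label{class}
\bq\in L^6(t_1,t_2;H^1(\Omega^L))\cap H^1(t_1,t_2;L^2(\Omega^L)),\qquad\psi\in L^6(t_1,t_2;H^2_0(\Gamma)),
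\end{equation}
whose support in time is compact in $(t_1,t_2)$, or in $[0,t_2)$ if $t_1=0$.
\end{lem}

\begin{proof}
Let $h\ge m>0$ on $[t_1,t_2]$. Since $\nabla h$ is bounded in every $L^p$ with $p<\infty$, the function $\bu(t,X,sh(t,X))$ belongs to $L^2_tW^{1,15/8}\subset L^2_tL^5$ on $\Gamma\times(0,1)$. Interpolation with \eqref{bounds} gives $\chi_h\bu\in L^{12/5}_tL^4_x$. So both sides of \eqref{weak} are continuous in the norms \eqref{class}, and it suffices to approximate $\bq$ by test functions from Definition \ref{def}.

By \eqref{col}, $\psi(t)$ has mean zero. Let $\mathcal G$ be the right inverse of the divergence on $\Gamma$, and take a smooth $\theta$ with $\theta(0)=0$, $\theta(m)=1$ and $\theta'\in C_c^\infty(0,m)$. Put
\[
R\psi=\E\big(-\theta'(z)\mathcal G\psi\big)=\big(-\theta'(z)\mathcal G\psi,\ \theta(z)\psi\big).
\]
After mollification in time (with reflection at $t=0$), $\psi$ can be approximated by finite sums of smooth functions of $t$ times mean-zero elements of $C_c^\infty(\Gamma)$. Applying $R$ gives admissible approximations of $R\psi$.

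The remainder $\mathbf p=\bq-R\psi$ is solenoidal, lies in $H^1(\R^3)$ for a.e.\ $t$, and vanishes outside $\Omega_{h(t)}$. It is the limit, as $\lambda\downarrow1$, of the solenoidal fields $(\lambda\mathbf p',p_3)(t,X,\lambda z)$, which vanish for $z>h/\lambda$. Fix $\lambda$. By a partition of unity in time, we may assume that $h/\lambda<\tilde h<h$ near the time support of this field, for a smooth $\tilde h=\tilde h(X)$. The field then takes values in the solenoidal $H_0^1$ fields of the fixed Lipschitz domain $\Omega_{\tilde h}$. So it can be approximated by finite sums of smooth functions of $t$ times solenoidal $C_c^\infty(\Omega_{\tilde h})$ fields, and these sums are admissible.
\end{proof}

\subsection{The distance estimate}

From now on we assume the hypotheses of either part of Theorem \ref{damped}. In view of \eqref{holder} and $h=1$ on $\partial\Gamma$, we can fix $\zeta\in C_c^\infty(\Gamma)$, depending only on the data, with $0\le\zeta\le1$ and $\zeta=1$ on $\{h(t)<1/2\}$ for all $t$. Put
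\[
w=\zeta h\ge0,\qquad y_r=\|\nabla\Delta J_rw\|_2,\qquad Y_r=1+y_r\qquad(r\ge0),
\]
so that $\|J_rw\|_{H^3}\le CY_r$. We allow an additional repulsive potential. Let $P\in C^2(\R)$ be convex and nonnegative, with $P=0$ on $[\frac12\min h_0,\infty)$, and set $\Pi_P(\eta)=\Pi(\eta)+\int_\Gamma P(1+\eta)$. The force $\Pi_P'$ satisfies (F1) and (F2) with the same $\kappa$ and $C^*$, and $E_0$ is unchanged. So the constants in \eqref{bounds}, \eqref{holder} and \eqref{b4}, and the function $\zeta$, do not depend on $P$.

\begin{lem}\label{dist}
Let $(\bu,\eta)$ be a weak solution for the potential $\Pi_P$, with $h>0$ on $[0,T]\times\overline\Gamma$. Then for a.e.\ $t<T$
\begin{equation}\label{de}
\int_\Gamma\frac1{h(t)}+\gamma_2Y_0(t)^2+\int_0^tY_0^2\le C(1+t),
\end{equation}
where $C$ is independent of $P$, $T$ and the minimum of $h$.
\end{lem}

We use the multiplier of \cite{GH}, in the 3D form given in \cite{BKLM1}, after localizing and mollifying it. The new point is the treatment of the error terms. We move vertical derivatives from the multiplier onto $\bu$. The negative powers of $h$ that remain are controlled by \eqref{col} and Lemma \ref{LV}, so no $L^\infty$ bound for $\nabla^2h$ and no bound for $\partial_t\bu$ is needed.

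\begin{proof}
\emph{Step 1: preparations.} Because of the damping, $v(t)\in H_0^1(\Gamma)$ for a.e.\ $t$. Then $\bu(t)\in H^1(\Omega^L)$. To see this, let $f=u_3-v$ and $\theta_\delta=\theta((h-z)/\delta)$, where $\theta$ is smooth, zero on $(-\infty,1]$ and one on $[2,\infty)$. By \eqref{col}, $\|f\nabla\theta_\delta\|_{L^1(\Omega^L)}\le C\sqrt\delta\int_\Gamma(1+|\nabla h|)\omega\to0$. So the distributional gradient of $f=\lim\theta_\delta f$ in $\Omega^L$ is $\chi_h\nabla f$. By \eqref{bounds},
\[
D:=\|\bu\|_{H^1(\Omega^L)}^2+\|v\|_{H^1}^2+\gamma_2\|v\|_{H^2}^2\quad\text{satisfies}\quad\int_0^TD\le C .
\]
Let $U(X)=\|\bu(X,\cdot)\|_{L^2(0,h)}$. From \eqref{col}, and from Ladyzhenskaya's inequality on horizontal sections,
\begin{equation}\label{U}
U\le h\omega,\qquad\|U\|_4^2\le\int_0^L\|\bu(\cdot,z)\|_4^2\,dz\le CD^{1/2}.
\end{equation}

\emph{Step 2: the multiplier.} Let $\vartheta(s)=3s^2-2s^3$ on $[0,1]$, with $\vartheta=0$ for $s<0$ and $\vartheta=1$ for $s>1$. For $r\ge0$ define
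\[
g=g_r=\nabla(\zeta J_r^2w),\qquad\Psi=g\,\vartheta(z/h),\qquad\bq=(\partial_z\Psi,-\nabla_X\cdot\Psi),\qquad\psi=-\nabla\cdot g .
\]
Uniformly in $r$,
\begin{equation}\label{g}
\|g\|_{H^1}\le C,\qquad\|g\|_{H^2}\le CY_r,\qquad\|\partial_tg\|_2\le CD^{1/2}.
\end{equation}
We introduce the quantities
\[
\beta=\frac{|g|}{\sqrt h},\qquad A=|\nabla g|+\beta b,\qquad N=\|\nabla^2g\|_2+\|Ab\|_2+\|\beta\nabla^2h\|_2 .
\]
Direct differentiation gives, in $\Omega_h$,
\begin{equation}\label{ptw}
\begin{gathered}
|\bq|\le C\big(\beta h^{-1/2}+A\big),\qquad|\partial_t\Psi|\le|\partial_tg|+C\beta|v|h^{-1/2},\\
\sqrt h\,|\nabla_X^2\Psi|\le C\big(|\nabla^2g|+Ab+\beta|\nabla^2h|\big),
\end{gathered}
\end{equation}
while $\Psi=g$ above the plate. In particular $\|\nabla_X^2\Psi\|_{L^2(\Omega_h)}\le CN$ and
\[
|(\bu,\bq)_h|\le Ce_r,\qquad e_r:=1+\|\beta\|_4+\|A\|_2 .
\]
Let $r>0$. Then $g$ is smooth and compactly supported in $X$, and Lipschitz in $t$. As $\vartheta'$ is Lipschitz, $h\in L^\infty_tH^2$ and $v\in L^2_tH^1$, the field $\bq$ satisfies \eqref{class}, and $\bq(t)\in V(h(t))$. Applying Lemma \ref{dense} to $\bq$ times cut-off functions of time, we get for a.e.\ $t$
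\begin{equation}\label{tested}
\int_0^t\Big(\B(\bq)-(\bu,\partial_t\bq)_h+\int_\Gamma P'(h)\psi\Big)\le C\big(e_r(0)+e_r(t)\big).
\end{equation}

\emph{Step 3: viscosity, inertia and convection.} Since $\partial_z^3\Psi=-12g/h^3$ in $\Omega_h$, and $\bu'$ vanishes at both ends of each vertical segment, $\int_{\Omega_h}\partial_z\bu'\cdot\partial_z\bq'=12\int_\Gamma Q\cdot g/h^3$. In the terms $\nabla_X\bu':\nabla_X\partial_z\Psi$ and $\partial_zu_3\partial_zq_3=(\nabla_X\cdot\bu')\,\partial_z\nabla_X\cdot\Psi$ we exchange derivatives by \eqref{swap}. The result is
\[
\int_{\Omega_h}\nabla\bu:\nabla\bq=12\int_\Gamma\frac{Q\cdot g}{h^3}+\int_{\Omega_h}\Big(\partial_z\bu'\cdot\Delta_X\Psi+(\partial_z\bu'-\nabla_Xu_3)\cdot\nabla_X(\nabla_X\cdot\Psi)\Big),
\]
and the last integral is bounded by $CD^{1/2}N$.

For the inertial term we add and subtract the integral over $\Omega^L\setminus\Omega_h$ and integrate by parts:
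\[
(\bu,\partial_t\bq)_h=\int_{\Omega^L}(\nabla_Xu_3-\partial_z\bu')\cdot\partial_t\Psi+\int_\Gamma\nabla\big((1-L+h)v\big)\cdot\partial_tg .
\]
By \eqref{g} and \eqref{ptw}, $\|\partial_t\Psi\|_{L^2(\Omega^L)}\le CD^{1/2}+C\|\beta\|_4\|v\|_4$. Also $\|v\nabla h\|_2\le C\|v\|_4\le CD^{1/2}$. Hence $|(\bu,\partial_t\bq)_h|\le CDe_r$.

For the convective term we use Lemma \ref{basic}(3), \eqref{ptw} and \eqref{U}, which gives $Uh^{-1/2}\le(U\omega)^{1/2}$:
\begin{align*}
\Big|\int_{\Omega_h}(\bu\cdot\nabla)\bq\cdot\bu\Big|&\le\int_\Gamma v^2|\psi|+C\int_\Gamma\big(\omega UA+\omega^{3/2}U^{1/2}\beta\big)\\
&\le CD+C\|\omega\|_2\|U\|_4\|A\|_4+C\|\omega\|_2^{3/2}\|U\|_4^{1/2}\|\beta\|_8\\
&\le C\big(D+D^{3/4}\|A\|_4+D^{7/8}\|\beta\|_8\big).
\end{align*}

\emph{Step 4: the elastic and damping terms.} Let $W=J_r^2w$ and $f\in H^2(\Gamma)$. The difference $\Delta^2(\zeta W)-\zeta\Delta^2W$ is bounded in $L^2$ by $CY_r$. The difference $\Delta(\zeta f)-\zeta\Delta f$ has compact support and is bounded in $H^1$ by $C\|f\|_{H^2}$. Since $\Delta\psi=-\Delta^2(\zeta W)$, it follows that
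\[
\Big|\int_\Gamma\Delta f\Delta\psi-\int_{\R^2}\nabla\Delta J_r(\zeta f)\cdot\nabla\Delta J_rw\Big|\le C\|f\|_{H^2(\Gamma)}Y_r .
\]
We apply this to $f=h$, and to $f=v$ if $\gamma_2>0$. By (F3) and $\|\psi\|_{H^1}\le CY_r$,
\[
\int_\Gamma\Delta\eta\Delta\psi+a(v,\psi)+\langle\F(\eta),\psi\rangle\ge y_r^2+\frac{\gamma_2}2\frac d{dt}y_r^2-C(1+D^{1/2})Y_r .
\]
The assumption on $\eta_0$ gives $\gamma_2y_r(0)^2\le C$. Thus \eqref{tested} and Step 3 yield
\begin{equation}\label{master}
\frac{\gamma_2}2y_r(t)^2+\int_0^t\Big(y_r^2+12\mu\int_\Gamma\frac{Q\cdot g}{h^3}+\int_\Gamma P'(h)\psi\Big)\le C\Big(e_r(0)+e_r(t)+\int_0^tM_r\Big),
\end{equation}
where $C$ depends only on the data and
\[
M_r=De_r+D^{1/2}N+D^{3/4}\|A\|_4+D^{7/8}\|\beta\|_8+(1+D^{1/2})Y_r .
\]

\emph{Step 5: removal of the mollifier.} Suppose that for some constant $\Lambda$
\begin{equation}\label{star}
e_r\le\Lambda,\qquad N+\|A\|_4^2+\|\beta\|_8^4\le\Lambda Y_r .
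\end{equation}
Then $M_r\le C_\Lambda(D+D^{1/2}Y_r+D^{3/4}Y_r^{1/2}+D^{7/8}Y_r^{1/4}+Y_r)$, and Young's inequality gives
\begin{equation}\label{young}
CM_r\le\tfrac12y_r^2+C_\Lambda(1+D).
\end{equation}
By \eqref{g} and the Sobolev and Ladyzhenskaya inequalities,
\begin{equation}\label{g2}
\|g\|_8+\|\nabla h\|_8\le C,\qquad\|\nabla g\|_4^2+\|g\|_\infty\le CY_r .
\end{equation}
Since $\|Ab\|_2\le\|A\|_4\|b\|_4$, this proves \eqref{star} for all $r>0$, with $\Lambda$ depending on $\min h$ but not on $r$. The terms with $Q$ and $P'$ in \eqref{master} are also bounded independently of $r$. So $\int_0^Ty_r^2$ stays bounded as $r\to0$, and $w\in L^2(0,T;H^3(\R^2))$.

Now $g_r\to g_0$ in $H^1$ for every $t$, and in $H^2$ for a.e.\ $t$. Also $y_r\le y_0$, so \eqref{young} provides an integrable majorant for $M_r$. Letting $r\to0$ along a sequence, we obtain \eqref{master} with $r=0$.

\emph{Step 6: the uniform bound.} We claim that for $r=0$, \eqref{star} holds with $\Lambda$ depending only on the data. On the set $\{h\ge1/2\}$ the required bounds follow from \eqref{g} and \eqref{g2} as before. On the open set $\{h<1/2\}$ we have $h=w$, $g=\nabla w$, $\beta=b=|\nabla w|/\sqrt w$ and $A=|\nabla^2w|+b^2$. Lemma \ref{LV}, applied to $w$ with $p=2$ and $p=4$, gives on this set
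\[
\|b\|_4\le C,\qquad\|b\|_8^4\le C\|\nabla^2w\|_{L^4(\R^2)}^2\le CY_0 .
\]
Consequently, on this set $\|A\|_2\le C$, $\|A\|_4^2\le CY_0$ and $\|\beta\nabla^2h\|_2\le\|Ab\|_2\le CY_0^{1/2}$. The claim follows, and so \eqref{young} holds with a constant depending only on the data.

It remains to treat the left side of \eqref{master}. Since $P''(h)$ vanishes where $h\ge1/2$,
\[
\int_\Gamma P'(h)\psi=\int_\Gamma P''(h)\nabla h\cdot g=\int_\Gamma P''(h)|\nabla h|^2\ge0 .
\]
Finally, $\partial_th=-\nabla\cdot Q$ gives $\frac d{dt}\int_\Gamma h^{-1}=2\int_\Gamma Q\cdot\nabla h/h^3$, and $g=\nabla h$ where $h<1/2$. Therefore
\[
12\mu\int_\Gamma\frac{Q\cdot g}{h^3}\ge6\mu\frac d{dt}\int_\Gamma\frac1h-CD^{1/2}.
\]
Inserting these inequalities and \eqref{young} in \eqref{master}, we arrive at \eqref{de}.
\end{proof}

\subsection{Proof of Theorem \ref{damped}}

In the situation of Lemma \ref{dist}, Lemma \ref{min}(2) gives
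\begin{equation}\label{logm}
0\le\log\frac1{m(t)}\le C(1+t)^2Y_0(t)^2\qquad\text{for a.e.\ }t<T .
\end{equation}

We start with part (2). Take $P=0$ and let $T<T_*$ be any time before the first contact. By \eqref{de}, $Y_0(t)^2\le C(1+t)$, so \eqref{logm} gives $m(t)\ge\exp(-C(1+t)^3)$ for a.e.\ $t<T$. The function $m$ is continuous and $C$ does not depend on $T$. Hence there is no first contact time, and the bound holds on all of $[0,T_*)$.

For part (1) we keep the plate away from the bottom by a repulsive potential, in the manner of \cite{HK}. For $0<\eps<\frac14\min h_0$ let $P_\eps(s)=\eps^{-8}((2\eps-s)^+)^3$. Theorem \ref{main} provides a global weak solution $(\bu_\eps,\eta_\eps)$ for the potential $\Pi_{P_\eps}$. By \eqref{en}, (F2) and continuity, $\int_\Gamma P_\eps(h_\eps(t))\le C$ for all $t$. If $h_\eps(t)$ vanished somewhere, then by \eqref{holder} it would be at most $\eps$ on a disc of radius $c\eps^2$, and this integral would be at least $\pi c^2/\eps$. So $h_\eps>0$ everywhere when $\eps$ is small. By \eqref{de} and \eqref{logm}, $h_\eps$ satisfies \eqref{ae} uniformly in $\eps$.

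Along a sequence $\eps\to0$ we have $h_\eps\to h$ locally uniformly, and (C1), (C2) hold. Let $\bq$ be a test function for $h$. For small $\eps$ it is also a test function for $h_\eps$, and $h_\eps>2\eps$ on the support of $\psi$. So the term with $P_\eps'$ is absent from the weak formulation. In particular, the time derivative of the function in (C3) is bounded by $C_\varphi(1+\|\bu_\eps\|_{V(h_\eps)})$, and (C3) holds. Lemmas \ref{wc} and \ref{sc} now allow us to pass to the limit in \eqref{weak}. They also give \eqref{en}, once the nonnegative term $\int P_\eps(h_\eps)$ is dropped. The limit is a global weak solution for the potential $\Pi$, and it satisfies \eqref{ae} by Fatou's lemma. The assertion on the Hausdorff measure is Lemma \ref{min}(1).\qed

\appendix
\section{The plate models}\label{appA}

For the parameter ranges and for (F2) we refer to \cite[Appendix A]{TW}. Here we check (F1) and (F3), omitting the fixed load in $L^2(\Gamma)$. If $\eta_k\rightharpoonup\eta$ in $H_0^2(\Gamma)$, then $\eta_k\to\eta$ uniformly and $\nabla\eta_k\to\nabla\eta$ in every $L^p$, $p<\infty$. Hence the \textbf{Kirchhoff} and \textbf{Berger} forces
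\[
-\nabla\cdot\big(c_1|\nabla\eta|^q\nabla\eta-c_2|\nabla\eta|^r\nabla\eta\big)+f(\eta),\qquad-\big(c_1\|\nabla\eta\|_2^2-c_2\big)\Delta\eta,
\]
with $f$ locally Lipschitz, converge strongly in $H^{-1}(\Gamma)$. This gives both properties.

The \textbf{von K\'arm\'an} force is $-[\eta,\Phi+F_0]$. Here $[f,k]=\nabla\cdot(\operatorname{cof}\nabla^2k\,\nabla f)$, $F_0\in H^4(\Gamma)$, and $\Phi\in H_0^2(\Gamma)$ solves $\Delta^2\Phi=-[\eta,\eta]$. The form $\int[f,k]\psi$ is symmetric on $H_0^2(\Gamma)^3$, so $\|[f,k]\|_{H^{-2}}\le C\|\nabla f\|_4\|\nabla k\|_4$. As $\eta\mapsto[\eta,F_0]$ is bounded and linear into $L^2$, (F1) follows. For smooth $\Gamma$, elliptic regularity gives $\|\Phi\|_{W^{2,4}}\le C\|[\eta,\eta]\|_1$, and (F3) follows from the divergence form of the bracket.

\section{Two lemmas on nonnegative functions}\label{appB}

The first lemma is due to Lions and Villani \cite{LV}. We include its short proof.

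\begin{lem}\label{LV}
Let $2\le p<\infty$, and let $f\in W^{2,p}_{loc}(\R^2)$ be nonnegative and constant outside a bounded set. Then $\||\nabla f|^2/f\|_{L^p(\{f>0\})}\le C_p\|\nabla^2f\|_p$.
\end{lem}

\begin{proof}
If $f$ is smooth and positive, then
\[
(p-1)\int\frac{|\nabla f|^{2p}}{f^p}=\int f^{1-p}\,\nabla\cdot\big(|\nabla f|^{2p-2}\nabla f\big)\le C_p\int\Big(\frac{|\nabla f|^2}f\Big)^{p-1}|\nabla^2f|,
\]
and H\"older's inequality applies. In general, use this for $J_\eps f+\eps$ together with Fatou's lemma.
\end{proof}

\begin{lem}\label{min}
Let $h\ge0$ be a profile with $S=\int_\Gamma h^{-1}<\infty$.
\begin{enumerate}
\item[(1)] $\mathcal H^{2/3}(\{h=0\})=0$.
\item[(2)] Suppose that $m=\min h>0$, and that $h$ agrees on $\{h<1/2\}$ with some $w\in H^3(\R^2)$. Let $Y=1+\|w\|_{H^3}$. Then $\log(1/m)\le C(1+Y^2S^2)$, where $C$ depends only on a bound for $\|h-1\|_{H^2}$.
\end{enumerate}
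\end{lem}

\begin{proof}
Let $B_r$ be the disc of radius $r$ about a point $X_0$, and $\bar h(r)$ the mean of $h$ over $\partial B_r$. The divergence theorem and Jensen's inequality give
\begin{equation}\label{circ}
\bar h(r)=h(X_0)+\int_0^r\frac1{2\pi s}\int_{B_s}\Delta h\,dX\,ds,\qquad\int_{B_r}\frac1h\ge\int_0^r\frac{2\pi s}{\bar h(s)}\,ds .
\end{equation}

(1) Let $\nu=(h^{-1}+|\Delta h|^2)\,dX$, a finite measure on $\Gamma$. Let $h(X_0)=0$ and $B_r\subset\Gamma$. By \eqref{circ}, $\bar h(s)\le Cs\,\nu(B_r)^{1/2}$ for $s\le r$, and then $\nu(B_r)\ge cr\,\nu(B_r)^{-1/2}$. Thus $\nu(B_r)\ge cr^{2/3}$. By the Vitali covering lemma, $\mathcal H^{2/3}(\{h=0\})\le C\nu(O)$ for every open $O\subset\Gamma$ containing $\{h=0\}$. This set is Lebesgue null, so $\nu(O)$ can be made arbitrarily small.

(2) By H\"older continuity there is $r_0\in(0,1/2)$ such that $h<1/2$ on $B_{r_0}$ whenever $h(X_0)<1/4$. We may assume $m<r_0^2$, and we choose $X_0$ with $h(X_0)=m$. Let $l(s)=\log(e/s)$. We use the Sobolev inequality $\|f\|_{L^p(\R^2)}\le C\sqrt p\,\|f\|_{H^1}$, $p\ge2$, with $f=\Delta w$ and $p=2l(s)$. It shows that the mean of $|\Delta w|$ over $B_s$ is at most $CY\sqrt{l(s)}$. As $s\sqrt{l(s)}$ increases on $(0,1]$, \eqref{circ} gives
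\[
\bar h(s)\le m+CYs^2\sqrt{l(s)}\le CYs^2\sqrt{l(s)}\qquad\text{for }\sqrt m\le s\le r_0 .
\]
Therefore
\[
S\ge\frac cY\int_{\sqrt m}^{r_0}\frac{ds}{s\sqrt{l(s)}}=\frac{2c}Y\Big(\sqrt{l(\sqrt m)}-\sqrt{l(r_0)}\Big),
\]
and the estimate follows.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{BKLM1} M. Bukal, I. Kukavica, L. Li, B. Muha, A no-contact result for a plate-fluid interaction system in dimension three, arXiv:2510.09992.
\bibitem{BKLM2} M. Bukal, I. Kukavica, L. Li, B. Muha, A global existence result on weak solutions for the 3D Navier-Stokes-plate system with no contact, arXiv:2511.22754.
\bibitem{CGH} J.-J. Casanova, C. Grandmont, M. Hillairet, On an existence theory for a fluid-beam problem encompassing possible contacts, J. \'Ec. polytech. Math. 8 (2021), 933--971.
\bibitem{CDEG} A. Chambolle, B. Desjardins, M. J. Esteban, C. Grandmont, Existence of weak solutions for the unsteady interaction of a viscous fluid with an elastic plate, J. Math. Fluid Mech. 7 (2005), 368--404.
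\bibitem{Galdi} G. P. Galdi, An Introduction to the Mathematical Theory of the Navier-Stokes Equations, 2nd ed., Springer, 2011.
\bibitem{G} C. Grandmont, Existence of weak solutions for the unsteady interaction of a viscous fluid with an elastic plate, SIAM J. Math. Anal. 40 (2008), 716--737.
\bibitem{GH} C. Grandmont, M. Hillairet, Existence of global strong solutions to a beam-fluid interaction system, Arch. Ration. Mech. Anal. 220 (2016), 1283--1333.
\bibitem{HK} T. J. Healey, S. Kr\"omer, Injective weak solutions in second-gradient nonlinear elasticity, ESAIM Control Optim. Calc. Var. 15 (2009), 863--871.
\bibitem{KMT} M. Kampschulte, B. Muha, S. Trifunovi\'c, Global weak solutions to a 3D/3D fluid-structure interaction problem including possible contacts, J. Differential Equations 385 (2024), 280--324.
\bibitem{LR} D. Lengeler, M. R\r{u}\v{z}i\v{c}ka, Weak solutions for an incompressible Newtonian fluid interacting with a Koiter type shell, Arch. Ration. Mech. Anal. 211 (2014), 205--255.
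\bibitem{LV} P.-L. Lions, C. Villani, R\'egularit\'e optimale de racines carr\'ees, C. R. Acad. Sci. Paris S\'er. I 321 (1995), 1537--1541.
\bibitem{Liu} Y. Liu, Global strong solutions without contact for a viscous fluid interacting with a purely elastic beam, arXiv:2610.22090.
\bibitem{MC} B. Muha, S. \v{C}ani\'c, Existence of a weak solution to a nonlinear fluid-structure interaction problem modeling the flow of an incompressible, viscous fluid in a cylinder with deformable walls, Arch. Ration. Mech. Anal. 207 (2013), 919--968.
\bibitem{MS} B. Muha, S. Schwarzacher, Existence and regularity of weak solutions for a fluid interacting with a non-linear shell in three dimensions, Ann. Inst. H. Poincar\'e C 39 (2022), 1369--1412.
\bibitem{RS} R. Rossi, G. Savar\'e, Tightness, integral equicontinuity and compactness for evolution problems in Banach spaces, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) 2 (2003), 395--431.
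\bibitem{T} S. Trifunovi\'c, Contact in fluid-plate interaction: formation and detachment, arXiv:2505.10508.
\bibitem{TW} S. Trifunovi\'c, Y.-G. Wang, Existence of a weak solution to the fluid-structure interaction problem in 3D, J. Differential Equations 268 (2020), 1495--1531.
\end{thebibliography}

\end{document}
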